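# Prefix discrepancy is polylogarithmic in the dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every finite sequence of vectors in the Euclidean unit ball of $\mathbb R^d$ has signs for which all prefix sums have $\ell_\infty$-norm $O(\log^7 d)$, whatever the length of the sequence. The previous length-independent bound was $O(\sqrt d)$, and $\Omega(\sqrt{\log d})$ is necessary. It follows that the Steinitz constant of $\ell_\infty^d$ is $O(\sqrt d\log^7 d)$. This proves the $\ell_\infty$ Steinitz conjecture up to a polylogarithmic factor; the previous bound was linear in $d$.

## 1. Introduction

Ezra and Lovett [EL] studied the Beck–Fiala conjecture for random set systems, seeking bounds independent of the number of elements. In 2026, Guo, Fang and Lu [GFL] proved that conjecture and the stronger Komlós conjecture; see also [KL]. These results bound one signed sum. We consider the problem of bounding all prefix sums with a single signing, which underlies the Steinitz problem and flow-time scheduling [BJMSS, BRS].

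Throughout, $d\ge2$ and $|\cdot|$ is the Euclidean norm. Let $K(d)$ be the supremum, over all $n$ and all $v_1,\dots,v_n\in\mathbb R^d$ with $|v_t|\le1$, of
$$\min_{\varepsilon\in\{\pm1\}^n}\ \max_{k\le n}\Big\|\sum_{t\le k}\varepsilon_tv_t\Big\|_\infty .$$
The *Steinitz constant* of a norm is the least number $D$ such that every zero-sum family in its unit ball can be ordered with all partial sums of norm at most $D$.

To my knowledge, the best previous results are these.

- In every norm, signed prefix sums of unit vectors can be kept below $2d$ [BG], and the Steinitz constant is at most $d$ [GS]. For $\ell_\infty$, both are conjectured to be $O(\sqrt d)$, but no $o(d)$ bound was known. Spencer [Sp] proved the signed version for $n=d$.
- Banaszczyk [B2] bounded the displayed quantity by $O(\sqrt{\log (dn)})$, which grows with $n$.
- OpenAI [OAI] proved the Euclidean Steinitz conjecture and its signed version. This gives $K(d)=O(\sqrt d)$.
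- Kintali disproved the strong Komlós conjecture $K(d)=O(1)$ by showing $K(d)=\Omega(\sqrt{\log d})$; see [Ho].

**Theorem 1.** $K(d)=O(\log^7 d)$.

Thus $K(d)=(\log d)^{\Theta(1)}$.

**Corollary 2.** Let $2\le p\le\infty$. Every finite sequence in the unit ball of $\ell_p^d$ has signs with all prefix sums of $\ell_p$-norm $O(\sqrt d\log^7d)$. The Steinitz constant of $\ell_p^d$ is $O(\sqrt d\log^7 d)$.

*Proof.* Use $|v|\le d^{1/2-1/p}\|v\|_p$ and $\|x\|_p\le d^{1/p}\|x\|_\infty$. By Chobanyan's theorem [Ch], a bound on signed prefix sums that holds for all sequences in the unit ball also bounds the Steinitz constant. ∎

Hadamard matrices give the standard lower bound $\Omega(\sqrt d)$ in both statements. Applying Theorem 1 to incidence vectors gives a prefix form of the Beck–Fiala bound.

**Corollary 3.** Suppose an ordered ground set has $d$ distinguished subsets, and each element lies in at most $t$ of them. Then one coloring has discrepancy $O(\sqrt t\log^7d)$ on every initial segment of every subset.

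We do not obtain the conjectured $O(\sqrt d)$ exactly. The exponent 7 is not optimized, and the proof gives no efficient algorithm.

**Outline.** We relax signing to a convex game and use minimax to fix the adversary's distribution (§2). This assigns a *price* to moving the state in a given direction at a given time (§3). We then distribute the vectors over a tree of time intervals, with polynomially many vectors per node (§4). Within a node, a union bound costs only logarithmic factors (§5).

The difficulty is that many nested nodes contribute to the same prefix. Low-priced moves make their contributions orthogonal. They also cancel the coordinates that the adversary has become likely to choose. Martingale inequalities then bound the total (§6).

The relaxation is in the spirit of Banaszczyk's long-chord operation [B1]. Protecting dangerous coordinates goes back to Beck and Fiala [BF]. Lemma 7 is a version of the linear feedback in [ALS, OAI].

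## 2. A game and its dual

A state $X$ starts at $0$. In round $t$, a controller who knows the whole sequence $v_1,\dots,v_n$ picks $c_t\in[-2,2]$. An adversary then picks $\xi_t\in\{\pm1\}$, and the state moves by $(c_t+\xi_t)v_t$.

*If the controller can keep $\|X\|_\infty\le D$ throughout, then some signing has all prefix sums bounded by $D$.* Indeed, let $K_t$ be the set of states after round $t$ from which the controller can do so. Averaging strategies shows that $K_t$ is convex. If $x\in K_{t-1}$, then $x+[c-1,c+1]v_t\subseteq K_t$ for some $|c|\le2$. This interval contains $1$ or $-1$, so signs can be chosen inductively.

The controller's strategies form a compact convex set, and the states depend affinely on the strategy. By minimax, it suffices to answer an arbitrary joint distribution of
$$\xi\in\{\pm1\}^n,\qquad \tau\in[n],\qquad f\in\{\pm e_1,\dots,\pm e_d\},$$
with payoff $\mathbb E\langle f,X_\tau\rangle$. Fix such a distribution and put
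$$g_t=\mathbb E[\langle f,v_t\rangle 1_{\tau\ge t}\mid\xi_1,\dots,\xi_t],\qquad \lambda_t=\mathbb E[g_t\mid \xi_1,\dots,\xi_{t-1}],$$
$$S=\{s:\mathbb E|g_s|>2\mathbb E|\lambda_s|\},\qquad w_s=\mathbb E|g_s|,\qquad G=\sum_{s\in S}w_s .$$
The best response has payoff $\sum_t(\mathbb E[\xi_tg_t]-2\mathbb E|\lambda_t|)\le G$. So Theorem 1 follows from the next proposition.

**Proposition 4.** $G=O(\log^7d)$.

We assume $G\ge1$ from now on.

## 3. Time, prices and a grid

Place index $t$ at position $\theta_t$, where $\theta_1=0$ and
$$\theta_{t+1}-\theta_t=\Pr(\tau=t)+w_t1_{t\in S}+1/n .$$
Replace $\tau$ by a uniformly random point of $[\theta_\tau,\theta_{\tau+1})$, and identify each $s\in S$ with its position. Now $\tau\in[0,3G)$ has density at most 1.

Let $\mu$ be Lebesgue measure plus $\sum_{s\in S}w_s\delta_s$. For an interval $J$, let $J^-$ be $J$ with its last point of $S$, if any, removed. Then
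$$\sum_{s\in S\cap J^-}w_s\le|J|,\qquad \mu(J^-)\le2|J|.\tag{1}$$

For real $t$, let $\mathcal F_t$ be generated by the signs $\xi$ at positions strictly before $t$. Put
$$f_t=\mathbb E[f1_{\tau\ge t}\mid\mathcal F_t],\qquad N_t(x)=\mathbb E|\langle f_t,x\rangle| .$$
We call the seminorm $N_t$ the *price* at time $t$. Note that $\lambda_s=\langle f_s,v_s\rangle$. For $t\le t'$ and $\mathcal F_t$-measurable $\omega\ge0$, Jensen's inequality gives
$$\mathbb E[\omega|\langle f_t,x\rangle|]\le\mathbb E[\omega|\langle f_{t'},x\rangle|]+|x|\,\mathbb E[\omega 1_{t\le\tau<t'}].\tag{2}$$

Consider a random right-continuous step function $X$ starting at $0$. Suppose it jumps by $y_sv_s$ at each $s\in S$, where $y_s$ depends on the signs up to and including $\xi_s$. Suppose also that it jumps by $\mathcal F_t$-measurable vectors $\Delta X_t$ at finitely many other fixed times. Then
$$\mathbb E\langle f,X_\tau\rangle=\sum_s\mathbb E[y_sg_s]+\sum_t\mathbb E\langle f_t,\Delta X_t\rangle .\tag{3}$$
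We will construct paths for which the first sum is $\Omega(G)$, the second is negligible, and the left side is polylogarithmic.

**Parameters.** Put
$$P=(C_0dG)^{100},\quad L=\log P,\quad m=\lceil\log_2d\rceil,\quad R=60,\quad q=P^2,$$
$$T=\lceil C_1dL^2\rceil,\quad \kappa=(2dm)^{-T},\quad \eta=\kappa^2P^{-200},\quad \Lambda=\eta^{-2d}.$$
The letter $C$ denotes absolute constants independent of $C_0$, and $C_1$ is fixed in Lemma 6(b). We choose $C_0$ last, so that $P\ge C(dGL)^{70}$ for every $C$ that occurs. Note that $\log\Lambda\le Cd^2L^3$.

**The grid.** Let $H\in[3G,6G)$ be a power of two and let $\theta\in[0,H)$. *Grid intervals* are obtained by repeatedly halving $[-\theta,2H-\theta)$.

By John's theorem, there is a matrix $E_t\succeq0$ with $|E_tx|\le N_t(x)\le\sqrt d\,|E_tx|$. For a grid interval $I=[a,b)$, split $\mathbb R^d$ orthogonally according to the eigenvalues of $E_b$:

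- the *cheap* space, for eigenvalues at most $|I|/\Lambda$;
- the *expensive* space, for eigenvalues at least $\Lambda|I|$;
- the *middle* space, for the rest.

Call $I$ *wild* if $N_b(x)>(1+\eta)N_a(x)$ for some expensive $x$. Call it *exceptional* if it is wild or its middle space is nonzero. The largest grid interval is not exceptional, since there $N_b=0$.

**Lemma 5.** For some $\theta$, no grid endpoint lies in $S$, the wild intervals have total length at most $1$, and the exceptional intervals have total length at most $P$.

*Proof.* Let
$$\sigma_r(t)=\max_{\dim V=r}\ \min_{x\in V,\,|x|=1}N_t(x).$$
This lies between the $r$th largest eigenvalue of $E_t$ and $\sqrt d$ times that eigenvalue. By (2), $\sigma_r(t)+\Pr(\tau<t)$ is nondecreasing. Since $\sigma_r$ is nonnegative and eventually zero, its total variation is at most 2.

A nonzero middle space forces $\sigma_r(b)\in(|I|/\Lambda,\sqrt d\Lambda|I|)$ for some $r$. For fixed $b$ and $r$, this allows $O(\log\Lambda)$ lengths $|I|$. So for uniformly random $\theta$, these intervals have expected total length at most $CGd\log\Lambda\le P/2$. Fix a $\theta$ achieving this bound with no endpoint in $S$.

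It remains to bound the wild intervals. For $h>0$, let $\|x\|_t=N_t(x)+h|x|$, let $\mathcal B_t$ be its unit ball, and put
$$V_h(t)=-\log\operatorname{vol}\mathcal B_t+t\,d/h .$$
By (2), $\mathcal B_{t'}/(1+(t'-t)/h)\subseteq \mathcal B_t$ for $t\le t'$, so $V_h$ is nondecreasing.

Let $I=[a,b)$ be wild. Define its *scale* as the power of two $h$ for which its least expensive eigenvalue lies in $[h,2h)$. Then $|I|<2h/\Lambda$, and $\sigma_r(b)\in[h,2\sqrt d\,h]$ for some $r$.

A vector $x$ witnessing wildness has $N_b(x)\ge h|x|$, so $\|x\|_a\le(1-\eta/4)\|x\|_b$. Normalize $\|x\|_a=1$ and put $\mathcal B'=\mathcal B_b/(1+|I|/h)$. The sets $\mathcal B'$ and $(1-\eta/10)x+(\eta/10)\mathcal B'$ are disjoint subsets of $\mathcal B_a$. Hence $V_h(b)-V_h(a)\ge(\eta/20)^d$.

Over a grid interval $J$ of length $h$, comparison with ellipsoids shows that $V_h$ increases by at most
$$Cd\log d+\sum_r\mathrm{TV}_J\log_+(\sigma_r/h),$$
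where $\mathrm{TV}_J$ is total variation on the closure of $J$. Let $\chi$ be the trapezoidal function equal to 1 on $[1,2\sqrt d]$ and to 0 outside $[1/2,4\sqrt d]$. If $J$ contains a wild interval of scale $h$, then
$$1\le\sum_r\Big(\frac1h\int_J\chi(\sigma_r/h)+\mathrm{TV}_J\,\chi(\sigma_r/h)\Big).$$

Wild intervals of equal length are disjoint. Let $n_h$ be the largest number of them having scale $h$ and a common length. For every $\sigma$, summing over powers of two gives
$$\sum_h\big(\chi(\sigma/h)+|\chi'(\sigma/h)|\big)\le C\log d,\qquad \sum_{h\le\sigma}h/\sigma\le2 .$$
Therefore $\sum_hhn_h\le(20/\eta)^d\,CGd^2\log^2d$. The total length of the wild intervals is at most $4\Lambda^{-1}\sum_hhn_h\le1$. ∎

## 4. The tree

We identify quadratic forms with symmetric matrices. For positive definite $W$ and $\Phi$, their *parallel sum* is
$$(W:\Phi)(x)=\min_y\,[W(x-y)+\Phi(y)],\qquad W:\Phi=(W^{-1}+\Phi^{-1})^{-1}.$$
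With $D=W^{-1}-(W+\Phi)^{-1}$, the minimizer satisfies $x-y=DWx$, and $W:\Phi=WDW$.

Each node $A$ of our tree carries:

- a grid interval $I_A=[a_A,b_A)$ and an event $\Omega_A\in\mathcal F_{a_A}$;
- a function $\ell_A:[d]\to\{1,\dots,m\}$, recording which coordinates are protected;
- a positive semidefinite form $F_A$.

Some nodes are *marked*. The root is unmarked and carries the largest grid interval, the sure event, $\ell\equiv m$ and $F=0$. Write $A^{(i)}$ for the $i$th ancestor of $A$, with $A^{(0)}=A$. A node is processed as follows.

**Assigning vectors and splitting the interval.** Put $\omega_A=1_{\Omega_A}+\kappa$ and
$$\mu_A(J)=\mathbb E[\omega_A1_{\tau\in J}]+\sum_{s\in S\cap J}\mathbb E[\omega_A|g_s|]+\kappa|J|\ \le\ 3\mu(J).$$
Let $I_A^\circ$ be $I_A$ minus the points assigned to proper ancestors of $A$, and put $M_A=\mu_A(I_A^\circ)$. Let $\nu_A$ be the restriction to $I_A^\circ$ of
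$$\sum_{i=0}^Rq^i\,\mu_{A^{(i)}}/M_{A^{(i)}},$$
omitting ancestors that do not exist. *Assign* to $A$ the set $S(A)=\{s\in S:\nu_A\{s\}\ge P^{-10}\}$. The *child intervals* of $A$ are the maximal proper grid subintervals $J$ of $I_A$ with $\nu_A(J\setminus S(A))\le1/q$.

By the splitting rule at the parent, the terms $i\ge1$ of $\nu_A$ have total mass at most 1. Thus
$$1\le\nu_A(I_A)\le2,\qquad M_A\le\mu_{A^{(i)}}(I_A^\circ)\le q^{-i}M_{A^{(i)}}\quad(0\le i\le R).\tag{4}$$

**Quadratic forms.** For $t\in I_A$, define the norm
$$n_{A,t}(x)=|x|+q^R\,\mathbb E[\omega_A|\langle f_t,x\rangle|]/M_A .$$
By John's theorem, choose a form $\Phi_{A,t}$ with $n_{A,t}^2\le P^2\Phi_{A,t}\le d\,n_{A,t}^2$. For $0\le r\le m$, put
$$W_{A,r}(x)=|x|^2+F_A(x)+P^{30}\sum_{i:\,\ell_A(i)\le r}x_i^2 .$$
Let $\rho_A(t)$ be the largest $r$ for which
$$W_{A,r}:\Phi_{A,t}\ \preceq\ (1+1/m)\,(W_{A,0}:\Phi_{A,t}).$$
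Informally, the coordinates with $\ell_A(i)\le\rho_A(t)$ can be cancelled cheaply at time $t$.

**Ranks.** For a grid interval $I=[a,b)$, put, with $0/0=0$,
$$h_I=\frac{\mathbb E[f1_{\tau\in I}\mid\mathcal F_a]}{\Pr(\tau\in I\mid\mathcal F_a)},\qquad p_I(i)=\frac{\Pr(f=\pm e_i,\ \tau\in I\mid\mathcal F_a)}{\Pr(\tau\in I\mid\mathcal F_a)}.$$
The *rank* of $i$ at a node or child interval is the least $u\in\{1,\dots,m-1\}$ such that $p_I(i)\ge2^{-u}$ for that interval or the interval of an ancestor. If there is no such $u$, the rank is $m$. Ranks are random and never increase along a path.

**Children.** Let $J=[a,b)$ be a child interval of $A$, and let $B=A^{(R-1)}$.

- If $B$ does not exist or $\rho_B(a)=m$, create one unmarked child on $J$. It has event $\Omega_A$, function $\ell_A$ and form $F_B$ (zero if $B$ does not exist).
- Otherwise, consider the coordinates $i$ whose rank at $J$ is less than $\ell_A(i)$. If there are any, take the first one of least rank and lower its $\ell$-value to that rank. The resulting function is $\mathcal F_a$-measurable and has at most $2dm$ possible values. For each value, create a marked child on $J$ with that function, the corresponding part of $\Omega_A$, and form $F_B+\Phi_{B,a}$.

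By (4), $M_A$ decreases geometrically with depth, while $\mu_A\{s\}\ge\kappa w_s$. So by some finite depth, every $s$ is assigned on every branch containing it. We stop $R$ generations later. For each $s\in S$, the events $\Omega_A$ with $s\in S(A)$ partition the probability space.

**Lemma 6.**

(a) Each node has at most $P^3$ child intervals, and they partition its interval.

(b) Fix a root-to-leaf path, a residue class of depths modulo $R$, and $r\ge1$. The number of nodes $A$ in this class with $\rho_{A^{(R)}}(a_A)<r$ is at most $CL^2\,\#\{i:\ell_{\rm leaf}(i)\le r\}$. Each path has at most $T$ marked nodes.

(c) $F_A(v_s)\le1$ for $s\in S(A)$.

(d) We have
$$\sum_{A:\,S(A)\ne\emptyset}M_A\le P^{12},\qquad \sum_{A:\,I_A\text{ exceptional}}M_{A^{(1)}}\le P^7 .$$

*Proof.* (a) Using (1) and $M_{A^{(i)}}\ge\kappa|I_A|$, we get
$$\nu_A(J\setminus S(A))\le P^{-10}+Cq^R|J|/(\kappa|I_A|).$$
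So splitting ends after $C\log(P/\kappa)$ halvings. At each length, at most $2q$ intervals are split.

(b) Follow $\Psi=\log\det W_r-\log\det W_0\ge0$ along the class. Adding one coordinate to the sum defining $W_r$ raises $\Psi$ by at most $\log(1+P^{30})$. Adding $\Phi$ to both forms lowers $\Psi$ by
$$\log\det(W_r:\Phi)-\log\det(W_0:\Phi).$$
This is nonnegative, and it exceeds $\log(1+1/m)$ when $\rho<r$. That proves the first claim. Taking $r=m$ and summing over the $R$ classes proves the second, for a suitable $C_1$.

(c) The form $F_A$ is a sum of at most $T$ forms $\Phi_{B^{(R)},a_B}$, each with $s\in I_B^\circ$. By (2) and (4),
$$\mathbb E[\omega_{B^{(R)}}|\langle f_{a_B},v_s\rangle|]\le\mu_{B^{(R)}}(I_B^\circ)\le q^{-R}M_{B^{(R)}} .$$
Hence $F_A(v_s)\le4dT/P^2\le1$.

(d) We first show that every antichain $\mathcal A$ of nodes satisfies
$$\sum_{A\in\mathcal A}M_A\nu_A\le P\mu .\tag{5}$$
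By (4), $M_A\nu_A\le\sum_{i\le R}\mu_{A^{(i)}}$ on $I_A$. The nodes whose intervals contain a given time $t$ form a tree. It branches at most $2dm$ ways, and at most $T$ times on each path. So at most $1/\kappa$ members of $\mathcal A$ contain $t$.

For a fixed outcome, the nodes of this tree whose events occur form one path. At most $1+T(2dm)^R$ members of $\mathcal A$ containing $t$ lie within distance $R$ of that path. Thus, pointwise,
$$\sum_{A\in\mathcal A:\,t\in I_A}\ \sum_{i\le R}\omega_{A^{(i)}}\le(R+1)\big(2+T(2dm)^R\big)\le P/2 .$$
This gives (5).

The nodes to which a given $s$ is assigned form an antichain. So
$$\sum_AM_A\nu_A(S(A))\le PG\le P^2,$$
which proves the first bound. It also shows that parents $B$ with $\nu_B(S(B))\ge1/2$ contribute at most $2P^2\cdot2dmP^3$ to the second sum.

Let $B$ be any other parent and $J$ one of its child intervals. Let $\hat J\supset J$ be the grid interval of twice the length. Then $\nu_B(\hat J\setminus S(B))>1/q$, so $\nu_B(\hat J^-)\ge1/(2q)$. The nodes having $J$ as a child interval form an antichain. By (5) and (1), the masses $M_B$ of these parents sum to at most $8qP|J|$. Each has at most $2dm$ children on $J$. Summing over exceptional $J$ with Lemma 5 completes the proof. ∎

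## 5. The construction at one node

**Lemma 7.** Let $\alpha_1,\dots,\alpha_k$ be vectors of norm at most 1 in a Euclidean space, and let $0<\delta\le1$. There is a lower triangular matrix $Y$ with unit diagonal such that every row of $Y-\mathrm{Id}$ has norm at most $\delta$, and
$$\Big|\sum_{s\le j}(Yz)_s\alpha_s\Big|\le|z|/\delta\qquad\text{for all }j\text{ and }z .$$

*Proof.* Define $y=Yz$ recursively by $Z_jz=\sum_{s\le j}y_s\alpha_s$ and $y_j=z_j-\delta^2\langle Z_{j-1}z,\alpha_j\rangle$. By induction,
$$Z_jZ_j^\top\preceq\delta^{-2}(\mathrm{Id}-\delta^2\alpha_j\alpha_j^\top)^2+\alpha_j\alpha_j^\top\preceq\delta^{-2}\,\mathrm{Id}.$$
Both claims follow. ∎

Let $A_j$ be the unique node at depth $j$ whose interval contains $\tau$ and whose event occurs. These nodes form a random path.

For a node $B$, let $h_B^u$ be $h_{I_B}$ with all coordinates of rank other than $u$ set to zero. Let $A^\flat$ be the first marked node among $A,A^{(R)},A^{(2R)},\dots$, or the root if there is none. The *test vectors* of $A$ are $e_1,\dots,e_d$ and $h^1_{A^\flat},\dots,h^m_{A^\flat}$. They are $\mathcal F_{a_A}$-measurable.

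Let $\mathcal T_A$ be the set of left endpoints of the descendants $R$ generations below $A$. Put
$$D_{A,r,t}=W_{A,r}^{-1}-(W_{A,r}+\Phi_{A,t})^{-1}.$$

**Lemma 8.** Let $A$ have depth $j$, with $S(A)\neq\emptyset$ and $I_A$ not wild. There are $\mathcal F_t$-measurable vectors $X^r_{A,t}$, for $0\le r<m$ and $t\in\mathcal T_A$, with these properties.

(a) $X^r_{A,t}=0$ if $r<\rho_A(t)$.

(b) $|\langle\varphi,X^r_{A,t}\rangle|\le CL^{5/2}D_{A,r,t}(\varphi)^{1/2}$ for every test vector $\varphi$.

(c) With $t^*=a_{A_{j+R}}$,
$$\sum_{s\in S(A)}\mathbb E\big[(\tfrac78|g_s|-\tfrac54|\lambda_s|)1_{\Omega_A}\big]\le\mathbb E\Big[1_{A_j=A}\sum_{r<m}\langle f,X^r_{A,t^*}\rangle\Big]+CP^{-13}M_A+P^{-9}M_{A^{(1)}}1_{I_A\text{ exceptional}} .$$

*Proof.* Drop the subscript $A$ and write $I=[a,b)$. We have $k:=|S(A)|\le2P^{10}$ and $|\mathcal T|\le(2dmP^3)^R\le P^{181}$.

**Step 1: a deterministic trajectory for each vector.** For $s\in S(A)$, start with $x_s(s)=v_s$, of *type* $0$. At each later time $t\in\mathcal T$, let the new type $r$ be the maximum of the old type and $\rho(t)$. Then replace the current vector $x$ by $D_{r,t}W_rx$. Between these times the vector is constant.

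The new vector $x'$ satisfies
$$W_r(x')+\Phi_t(x-x')=(W_r:\Phi_t)(x).$$
The right side is at most $W_r(x)$ if the type is unchanged, and at most $(1+1/m)W_0(x)$ otherwise. The type changes at most $m$ times, and $W_0(v_s)\le2$ by Lemma 6(c). So $W_r(x_s(t))\le6$ for the current type $r$, and $\sum_t\Phi_t(\Delta x_s(t))\le C$. By Cauchy–Schwarz,
$$\sum_{t\in\mathcal T}n_t(\Delta x_s(t))\le CP|\mathcal T|^{1/2}\le P^{92}.\tag{6}$$

Given coefficients $y_s$, put $X_t=\sum_{s\le t}y_sx_s(t)$ for $t\in I$, and $X_t=0$ elsewhere. Let $X_t^r$ be the part of this sum whose current type is $r$.

**Step 2: linear feedback.** Suppose $x_s$ acquires type $r$ at some time. From that moment, consider the auxiliary trajectory that uses the maps $D_{r,t}W_r$ at all later times. Each step decreases $W_r$ by a positive semidefinite form $|Q_{r,t}x|^2$ of the current vector $x$.

Let $\alpha_{s,r}$ list the vectors $Q_{r,t}x$ for $t\in\mathcal T$, with zeros in the earlier places, followed by $W_r^{1/2}$ times the final vector. If type $r$ is never acquired, put $\alpha_{s,r}=0$. Telescoping gives $|\alpha_{s,r}|^2\le6$. Telescoping from time $t$ onward gives
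$$W_r(X_t^r)\le\Big|\sum_{s\text{ of type }r\text{ at time }t}y_s\alpha_{s,r}\Big|^2 .$$
The indices in this sum are consecutive in $S(A)$, because the type at time $t$ is monotone in $s$.

Apply Lemma 7 to the vectors $(6m+6)^{-1/2}\bigoplus_r\alpha_{s,r}$ with $\delta=1/(208\sqrt L)$, and take $y=Yz$. For all $r$ and $t$,
$$W_r(X_t^r)^{1/2}\le CL|z| .\tag{7}$$

For $t\in\mathcal T$, we have $X^r_t=D_{r,t}W_rX'$, where $X'$ is a sum of at most $m+1$ vectors $X^{r'}_{t-}$. For each type $r'$ that occurs, $W_r:\Phi_t\preceq2W_{r'}$. Cauchy–Schwarz for the form $D_{r,t}$ now gives, for every $\varphi$,
$$|\langle\varphi,X^r_t\rangle|\le D_{r,t}(\varphi)^{1/2}\,(W_r:\Phi_t)(X')^{1/2}\le CL^2D_{r,t}(\varphi)^{1/2}|z| .\tag{8}$$

**Step 3: the state at the right endpoint.** Let $Vz$ be the middle-space component of $X_{b-}$. Take the lower triangular Cholesky factor $\Gamma$ with
$$\Gamma\Gamma^\top=(\mathrm{Id}+\Lambda^4V^\top V)^{-1},$$
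and put $z=\Gamma\zeta$. Then $\|\Gamma\|\le1$ and $\|V\Gamma\|\le\Lambda^{-2}$. Writing $\beta_s^2=1-\Gamma_{ss}^2$, we have
$$\sum_s\beta_s^2\le\log\det(\mathrm{Id}+\Lambda^4V^\top V)\le Cd\log\Lambda\cdot1_{I\text{ exceptional}} .\tag{9}$$
Also $y_s=\Gamma_{ss}\zeta_s+o_s$, where $o_s$ is a linear form in the earlier coordinates of $\zeta$, of norm at most $\delta+\beta_s$.

For fixed $\zeta$ with $|\zeta|\le1$, the cheap and middle components of $X_{b-}$ have total $N_b$-price at most $P|I|/\Lambda\le P^{-100}M$. Here we used $M\ge\kappa|I|$.

Write the expensive component as $V'\zeta$, and put $U=V'^\top f_b$ and $U_a=\mathbb E[U\mid\mathcal F_a]$. Apply (3) with a fixed unit vector $\zeta$, multiplying the whole path by $\omega\operatorname{sgn}\langle U_a,\zeta\rangle$. The terms at $S(A)$ total at most $CM$ in absolute value. So do those at $\mathcal T$, by (6). By (7), the left side is at most $CL^2M$ in absolute value. Hence $\mathbb E[\omega|\langle U_a,\zeta\rangle|]\le PM$. Summing over a basis gives
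$$\mathbb E[\omega|U_a|]\le P^{12}M .$$

For expensive $x$, we have $N_b(x)\le(1+\eta)N_a(x)$ and $|I||x|\le\eta N_b(x)$. Since $N_a(x)\le\mathbb E|\langle\mathbb E[f_b\mid\mathcal F_a],x\rangle|+|I||x|$, it follows that
$$N_b(x)\le(1+4\eta)\,\mathbb E|\langle\mathbb E[f_b\mid\mathcal F_a],x\rangle| .$$
Averaging over $x=V'\zeta$, with $\zeta$ uniform on the sphere, gives $\mathbb E|U|\le(1+4\eta)\mathbb E|U_a|$.

Let $\hat U=U_a/|U_a|$, or a fixed unit vector when $U_a=0$. We have $\big|U-|U|\hat U\big|^2=2|U|(|U|-\langle U,\hat U\rangle)$. Cauchy–Schwarz and $\mathbb E|U_a|\le P^{12}M/\kappa$ therefore give
$$\mathbb E\big|U-|U|\hat U\big|\le4\sqrt\eta\,\mathbb E|U_a|\le P^{-80}M,\qquad \mathbb E[|U|1_\Omega]\le2P^{12}M .\tag{10}$$

**Step 4: choosing $\zeta$.** Define a measure
$$d\pi=1_\Omega\Big(|U|+P^{-30}\sum_{s\in S(A)}|g_s|\Big)\,d\Pr .$$
Its total mass is at most $3P^{12}M$. Set $\zeta=0$ off $\Omega$. On $\Omega$, successively set
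$$\zeta_s=\operatorname{sgn}g_s-\mathbb E_\pi[\operatorname{sgn}g_s\mid\mathcal F_s],$$
taking the conditional expectation to be $0$ on $\pi$-null atoms.

Monitor the linear forms $o_s$ and $\langle\varphi,X^r_t\rangle$ in $\zeta$, for all test vectors $\varphi$, all $r\le m$ and all $t\in\mathcal T$. There are at most $P^{190}$ of them, and their coefficients are $\mathcal F_a$-measurable. As soon as a partial sum of one of them exceeds $50\sqrt L$ times that form's norm in absolute value, *stop* and set all remaining $\zeta_s$ to zero.

Under $\pi$, the $\zeta_s$ are martingale differences bounded by 2. By Azuma's maximal inequality, conditionally on $\mathcal F_a$, the stopping event has $\pi$-measure at most $P^{-80}M$. Consequently,
$$\sum_s\mathbb E[|g_s|1_{\rm stop}]\le P^{-50}M .\tag{11}$$
On every outcome, each monitored form is bounded by $52\sqrt L$ times its norm. With (8), this proves (b), also for $r=m$. It also gives $|o_s|\le\frac14+52\sqrt L\,\beta_s$. Property (a) holds by the definition of types.

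**Step 5: applying (3).** Put $\gamma_s=\mathbb E[|g_s|1_\Omega]$. The centering term and $o_s$ are $\mathcal F_s$-measurable, so
$$\mathbb E[y_sg_s]\ge\mathbb E\big[(|g_s|-\tfrac54|\lambda_s|)1_\Omega\big]-\mathbb E[|g_s|1_{\rm stop}]-C\sqrt L\,\beta_s\gamma_s .$$
Use $C\sqrt L\,\beta_s\le\frac18+C'L\beta_s^2$. If $A$ is not the root, then $\gamma_s\le P^{-10}M_{A^{(1)}}$, because $s$ was not assigned to the parent. By (9), the terms involving $\beta_s^2$ are covered by the last term of (c). The stopping terms are covered by (11).

Since $|y_s|\le C\sqrt L$, inequality (6) shows that the jumps at $\mathcal T$ contribute at most $P^{103}q^{-R}M=P^{-17}M$ to (3) in absolute value. The cheap and middle parts of the jump at $b$ contribute at most $2kP^{-100}M$. For the expensive part, the martingale property gives $\int\langle\hat U,\zeta\rangle\,d\pi=0$. By (10),
$$|\mathbb E\langle U,\zeta\rangle|\le2\sqrt k\,(P^{-80}+P^{-30})M .$$

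Next replace $X_\tau$ by $X_{t^*}$ on the event $A_j=A$; off that event, $X_\tau=0$. Each jump time lies in the intervals of at most $(2dm)^R\le P$ descendants at distance $R$. By (4), each of these descendants is visited with probability at most $q^{-R}M$. By (6), the replacement costs at most $P^{-16}M$.

Finally, $W_m\succeq P^{30}\mathrm{Id}$, so $\|X^m_{t^*}\|_\infty\le CL^{5/2}P^{-15}$. Discarding this part costs at most $P^{-13}M$. This proves (c). ∎

## 6. Summing over the tree

We now prove Proposition 4. At nodes not covered by Lemma 8, set $X^r_{A,t}=0$.

At a node with a wild interval, the last point of $S$ contributes at most $P^{-10}M_{A^{(1)}}$ to the left side of Lemma 8(c). By (1) and Lemma 5, all other points at all such nodes contribute at most 1 in total.

Sum Lemma 8(c) over the tree. Using Lemma 6(d) and $\mathbb E|\lambda_s|<w_s/2$, we obtain
$$\frac G4\le C+\sum_{r<m}\mathbb E\sum_j\big\langle f,X^r_{A_j,\,a_{A_{j+R}}}\big\rangle .\tag{12}$$

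Fix $r<m$ and a residue class of depths modulo $R$. We show that their contribution to (12) is at most $CL^{11/2}$.

Let $\mathcal G_j$ be generated by $A_j$ and the signs before $a_{A_j}$. This is a filtration. Since $\Omega_A\in\mathcal F_{a_A}$, we have
$$h_{I_{A_j}}=\mathbb E[f\mid\mathcal G_j],\qquad p_{I_{A_j}}(i)=\Pr(f=\pm e_i\mid\mathcal G_j).$$
Let $Z_u$ be the number of coordinates whose final rank is at most $u$. Then
$$\mathbb EZ_u\le2^u .\tag{13}$$
For $u<m$ this is Doob's maximal inequality, and for $u=m$ it follows from $d\le2^m$.

By Lemma 8(a), a term of (12) vanishes unless $A_{j+R}$ is marked. Put $j_0=0$, and let $j_1<j_2<\cdots$ be the marked depths in our class. These are stopping times, and there are at most $T$ of them. Put
$$B_e=A_{j_e-R},\quad t_e=a_{A_{j_e}},\quad Y_e=X^r_{B_e,t_e},\quad D_e=D_{B_e,r,t_e},\quad h_e=\mathbb E[f\mid\mathcal G_{j_e}].$$
Extend the sequence to $e=T$ by taking $j_e$ to be the final depth, with $Y_e=0$ and $D_e=0$. The contribution to be bounded is $\mathbb E\sum_e\langle h_e,Y_e\rangle$.

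Along the class, the forms $W_r$ increase, and at depth $j_e$ they increase by at least $\Phi_{B_e,t_e}$. Their inverses telescope, so on every outcome
$$\sum_eD_e\preceq\mathrm{Id}.\tag{14}$$
We split $h_e$ as $(h_e-h_{e-1})+h_{e-1}$.

**The increments.** By Lemma 8(b) for coordinate vectors, and by (14),
$$\sum_e|\langle h_e-h_{e-1},Y_e\rangle|\le CL^{5/2}\sum_i\Big(\sum_e(h_e(i)-h_{e-1}(i))^2\Big)^{1/2}.$$
Davis's inequality [Da] bounds the expected square function of a real martingale by a constant times its expected maximum absolute value. Put $p_i=\Pr(f=\pm e_i)$. By Doob's inequality,
$$\sum_i\mathbb E\max_e|h_e(i)|\le\sum_i\int_0^1\min(1,p_i/x)\,dx\le1+\log d .$$
So the increments contribute at most $CL^{7/2}$.

**The remaining terms.** Split $h_{e-1}$ by rank. Fix $u\in\{1,\dots,m\}$ and put $x_e=h^u_{A_{j_e}}$. Then $x_{e-1}$ is a test vector of $B_e$. By Lemma 8(b), it suffices to prove
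$$\mathbb E\sum_eD_e(x_{e-1})^{1/2}\,1_{Y_e\ne0}\le CL^2 .\tag{15}$$

First we count the relevant steps.

- Suppose $u>r$. Then $Y_e\ne0$ implies $\rho_{B_e}(t_e)\le r<u$. Since $\ell$-values are never below ranks, Lemma 6(b) allows at most $CL^2Z_u$ such steps.
- Suppose $u\le r$, and $\ell_{B_e}\le u$ on the support of $x_{e-1}$. Then $D_e(x_{e-1})\le P^{-30}$. These steps contribute at most $TP^{-15}\le1$ to (15).
- In the remaining case, some coordinate has rank at most $u$ at $B_e$ but $\ell_{B_e}$-value greater than $u$. By the rule for marked children, some $\ell$-value is lowered to at most $u$ at a depth in $(j_e-R,j_e]$. These depth ranges are disjoint, and there are at most $uZ_u$ such lowerings.

By Cauchy–Schwarz and (13), the left side of (15) is at most
$$1+\Big(CL^2\,2^u\cdot\mathbb E\sum_eD_e(x_{e-1})\Big)^{1/2}.\tag{16}$$

Next we use the Rademacher–Menshov decomposition. Each $x_e$ is $x_0$ plus $O(L)$ increments over dyadic intervals $[e',e'']\subseteq[0,T]$. By (14),
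$$\sum_eD_e(x_{e-1})\le CL\Big(|x_0|^2+\sum_{[e',e'']\text{ dyadic}}|x_{e''}-x_{e'}|^2\Big).$$
Put $\epsilon=2^{1-u}$. By the definition of rank, $|x_e(i)|\le\epsilon$, and so $|x_0|^2\le\epsilon$. Moreover, $x_e(i)=h_e(i)$ on the interval of indices where $i$ has rank $u$, and $x_e(i)=0$ elsewhere.

Fix one dyadic length. For each coordinate, at most two dyadic intervals of that length have exactly one endpoint where the rank is $u$. Together these contribute at most $2\epsilon^2Z_u$, which has expectation $O(\epsilon)$.

For intervals with both endpoints of rank $u$, let $\psi(x)=x^2$ for $|x|\le\epsilon$ and $\psi(x)=2\epsilon|x|-\epsilon^2$ otherwise. On such an interval, the squared increment equals
$$\psi(h_{e''}(i))-\psi(h_{e'}(i))-\psi'(h_{e'}(i))\,(h_{e''}(i)-h_{e'}(i)).$$
By convexity, this expression is nonnegative on every interval. By the martingale property, its expected sum over all intervals of the given length is at most $\mathbb E\psi(f(i))\le2\epsilon p_i$.

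Each of the $O(L)$ lengths therefore contributes $O(\epsilon)$. Hence $\mathbb E\sum_eD_e(x_{e-1})\le CL^22^{-u}$, and (16) proves (15).

**Conclusion.** Summing (15) over $u$ bounds the contribution of one type and one residue class by $CL^{11/2}$. There are $m\le L$ types and $R=60$ classes, so (12) gives
$$G\le CL^{13/2}=C\big(100\log(C_0dG)\big)^{13/2}.$$
Hence $G=O(\log^{13/2}d)$. This proves Proposition 4 and Theorem 1. ∎
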